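\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{subsection}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\Fu}{\mathfrak{u}}
\newcommand{\Fw}{\mathfrak{w}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bt}{\mathbf{t}}
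\newcommand{\blam}{\boldsymbol{\lambda}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Vg}{\mathrm{Vogan}}
\newcommand{\wh}{\widehat}
\newcommand{\bs}{\backslash}
\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjec}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Epsilon dichotomy over $\BR$]{Epsilon dichotomy over $\BR$ for strongly tempered spherical varieties}
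\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the tempered local Gross-Prasad conjecture over $\BR$ to strongly tempered spherical varieties, as conjectured by Wan and Zhang. One argument treats all models, including $(E_7,\PGL_2\ltimes U)$. Its main step is a formula, in terms of coadjoint orbits, for the multiplicity of every tempered representation. The results also hold for generic parameters off an explicit union of hyperplanes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\BR$, let $H\subset G$ be a closed subgroup, and let $\zeta:H\to\BG_a$ be a homomorphism. Put $X=H\bs G$. The stabilizer $H_x$ of a point $x$ carries a conjugate $\zeta_x$ of $\zeta$. For a Casselman--Wallach representation $\pi$ of $G(\BR)$, set
\begin{equation}\label{eq:mult}
m(\pi)=\sum_{x\in X(\BR)/G(\BR)}\dim\Hom_{H_x(\BR)}(\pi,e^{i\zeta_x}).
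\end{equation}
We assume that $(G,H,\zeta)$ is a \emph{strongly tempered triple} (Definition \ref{def:triple}). The main requirement is that $H$ act freely on an open orbit in the flag variety. The Gross-Prasad triples for $\SO(W)\times\SO(V)$ are examples. So are the ten models of Wan and Zhang \cite{WZ1}, after division by $Z_G\cap H$.

Suppose that $G$ is quasi-split. Twisting $X$ defines $m(\pi)$ on every pure inner form of $G$, and hence on the Vogan packet $\Pi^\Vg(\vphi)$ of an $L$-parameter $\vphi$. For a Gross-Prasad triple, this is the usual multiplicity on the relevant forms and zero on the others. Let $S_\vphi$ be the centralizer of $\vphi$ in $\wh G$, and let $\CS_\vphi=\pi_0(S_\vphi)$. A Whittaker datum attaches a character $\chi_\pi$ of $\CS_\vphi$ to each $\pi\in\Pi^\Vg(\vphi)$.

The colors of $X$ generate a finite set $\Theta$ of cocharacters. In the examples above, $\Theta$ is the set of weights of a symplectic representation $V_X$ of ${}^LG$, the \emph{dual representation}. When $V_X$ is \emph{anomaly free under endoscopy}, Wan and Zhang define, for semisimple $s\in S_\vphi$,
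\begin{equation}\label{eq:omega}
\omega_\vphi(s)=(\eta_s\circ\vphi)(-1)\;\veps\big(\tfrac12,V_X^{s=-1}\circ\vphi\big).
\end{equation}
These terms and the character $\eta_s$ are defined in Subsection \ref{subsec:conj}. For Gross-Prasad triples, $\omega_\vphi$ is the character of \cite{GP1,GP2}.

\begin{conjec}[{\cite{GP1,GP2}, \cite[Conj.~2.7, 2.9]{WZ3}}]\label{conj}
Let $\vphi$ be tempered.
\begin{enumerate}
\item There is exactly one $\pi_\vphi\in\Pi^\Vg(\vphi)$ with $m(\pi_\vphi)\neq0$, and $m(\pi_\vphi)=1$.
\item Suppose that $X$ has a dual representation which is anomaly free under endoscopy. Then $\omega_\vphi$ is a character of $\CS_\vphi$. There is a unique Whittaker datum for which $\chi_{\pi_\vphi}=\omega_\vphi$ for all $\vphi$.
\end{enumerate}
\end{conjec}

For real Gross-Prasad triples, Part (1) is due to Luo \cite{Luo} and Part (2) is the main theorem of Chen and Luo \cite{CL}. Both follow Waldspurger's $p$-adic work \cite{Wa}. Chen \cite{Ch} extended them to generic parameters. The analogue for real unitary groups was proved by Beuzart-Plessis \cite{BP} and Xue \cite{Xue}; see also \cite{CLR}.

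For their ten models, Wan and Zhang \cite{WZ2} deduce the real case from a geometric multiplicity formula. Over $\BR$ they have this formula for four of the models. Their result is conditional for the six models on $\mathrm{GU}_6$, $\mathrm{GSp}_{10}$, $\mathrm{GSp}_6\times\GL_2$, $\mathrm{GSO}_8\times\GL_2$, $\mathrm{GSO}_{12}$ and $E_7$. They also point out in \cite[\S2.5]{WZ3} that this method has to be carried out model by model.

Write $\vphi(z)=z^\lambda\bar z^{\lambda'}$ for $z\in\BC^\times$. We call $\vphi$ \textbf{non-resonant} if
\begin{equation}\label{eq:NR}
\pr v\lambda\pr v{\lambda'}<0\quad\text{for every $v\in\Theta$ with }\pr v\lambda\in\tfrac12+\BZ.
\end{equation}
When $V_X$ exists, this says that the $L$-factor of $V_X\circ\vphi|_{\BC^\times}$ is finite at $\frac12$. Tempered parameters are non-resonant. Our main result is the following.

\begin{thm}\label{thm:main}
Conjecture \ref{conj} holds for every strongly tempered triple over $\BR$ with $G$ quasi-split. Its conclusions hold more generally for all non-resonant generic parameters.
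\end{thm}

This contains the main theorem of \cite{CL} and removes the condition from the six cases above. The proof identifies $\pi_\vphi$ even when the hypothesis of Part (2) fails; see \eqref{eq:chi}. We do not treat resonant generic parameters, which for Gross-Prasad triples are covered by \cite{Ch}.

The proof uses no trace formula and no classification of the triples. For a maximal torus $T$ and a general $y\in\Ft^*(\BR)$, the variety
\[
X_y=\{x\in X\mid y=\zeta_x\text{ on }\Fh_x\}
\]
is a $T$-torsor. Theorem \ref{thm:orbit} says that a standard module attached to $(T,y)$ has multiplicity one if $X_y(\BR)\ne\emptyset$, and zero otherwise. To prove it, we translate the infinitesimal character far away without changing the multiplicity. There a boundary-value argument reduces the problem to discrete series of a Levi subgroup, which we treat by a semiclassical limit. We then show that the class of $X_y$ and the root number change sign across the same hyperplanes.

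Several ideas come from earlier work. The torsors $X_y$ and their microlocal meaning appear for Gan-Gross-Prasad pairs in Nelson--Venkatesh \cite{NV}. Constancy of multiplicities within interlacing patterns is studied for unitary and orthogonal pairs by Harris--Kobayashi--Speh \cite{HKS} and Kobayashi \cite{Ko}. The reduction to rank one through colors follows Sakellaridis \cite{Sa}. Our growth estimate adapts an argument of \cite[\S7.3]{BP}, and the rescaling argument is the one used for Bergman kernels \cite{GU,MM}.

\subsubsection{Organization}
Section \ref{sec:triples} contains the definitions. Section \ref{sec:orbits} studies the torsors $X_y$. Section \ref{sec:translation} proves the translation principle, and Section \ref{sec:formula} the multiplicity formula. Section \ref{sec:reduction} computes the root numbers and determines the Whittaker datum.

\section{Strongly tempered triples}\label{sec:triples}

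Gothic letters denote complex Lie algebras, and Borel subgroups need not be real. We write $\zeta$ also for its differential. Let $\bT$ be the abstract Cartan of $G$, with Lie algebra $\bt$, lattices $X^*$ and $X_*$, Weyl group $W$, and half sum of positive roots $\rho$. The characters $e^{i\zeta_x}$ define a Hermitian line bundle $\CL$ on $X(\BR)$, and
\[
m(\pi)=\dim\Hom_{G(\BR)}\big(\pi,C^\infty(X(\BR),\CL)\big).
\]

\subsection{Triples and colors}

Suppose that there is a Borel subgroup $B$ with $H\cap B=1$ and $HB$ open. Let $U$ be its unipotent radical. For a simple root $\alpha$, let $P_\alpha\supset B$ be the corresponding minimal parabolic subgroup. Then $H_\alpha=H\cap P_\alpha$ acts simply transitively on an open subset of the line $P_\alpha/B$. So it is $\BG_m$ or $\BG_a$, and we say that $\alpha$ has \textbf{type T} or \textbf{type U}, respectively.

\begin{defin}\label{def:triple}
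The triple $(G,H,\zeta)$ is \textbf{admissible} if
\begin{enumerate}
\item a Borel subgroup $B$ as above exists;
\item $\zeta$ is nontrivial on $H_\alpha$ for each $\alpha$ of type U;
\item $\BG_m$ acts on $X$ by $G$-automorphisms over $\BR$, with $\zeta_{t\cdot x}=t^k\zeta_x$ for some $k\ne0$.
\end{enumerate}
It is \textbf{strongly tempered} if moreover $\det\Ad$ is trivial on $H$.
\end{defin}

Conditions (1) and (2) express that the dual group of $X$ is $\wh G$ and that there is no root of type N. Condition (3) is empty if $\zeta=0$. For a Whittaker induction, a central cocharacter of the Levi subgroup supplies it. It implies that $m(\pi)$ is unchanged when $\zeta$ is multiplied by a positive number.

If $\alpha$ has type T, then $H_\alpha$ fixes two Borel subgroups on the line. Through each of them it maps to $\bT$. This gives two cocharacters $v_\alpha,v'_\alpha$, the \textbf{colors}, normalized to have pairing $1$ with $\alpha$. They satisfy
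\[
s_\alpha v_\alpha=-v'_\alpha,\qquad v_\alpha+v'_\alpha=\alpha^\vee .
\]
Let $\Theta=-\Theta$ be the union of the $W$-orbits of the colors. We regard it as a subset of $X_*(T)$ for every maximal torus $T$.

For $\chi\in X^*$, define a rational function on $X$ by $f_\chi(Hb)=\chi(b)$ for $b\in B$. Let $\CC\subset X^*\otimes\BR$ be the convex cone spanned by those $\chi$ for which $f_\chi$ is regular. Its elements are dominant.

\begin{lem}\label{lem:rho}
For a strongly tempered triple, $\rho$ is an interior point of $\CC$, and $\pr\rho v=\frac12$ for every color $v$. Hence $\pr{2\rho}v$ is odd for all $v\in\Theta$.
\end{lem}

\begin{proof}
The determinant of the map $\Fh\oplus\Fb\to\Fg$, $(Y,Z)\mapsto Y+\Ad(g)Z$, is a multiple of $f_{2\rho}(g)$. It vanishes exactly off $HB$. So $f_\chi f_{2\rho}^N$ is regular for any $\chi$ and large $N$. Next, $H_\alpha$ has determinant one on $\Fh/\Fh_\alpha\simeq\Fg/\Fp_\alpha$. Computing this determinant at a fixed Borel subgroup gives $\pr{2\rho-\alpha}v=0$.
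\end{proof}

Let $P=MU_P$ be a parabolic subgroup, and let $X_P\subset X$ be its open orbit. The group $U_P$ acts freely on $X_P$. The quotient $X_M=X_P/U_P$ is homogeneous under $M$, with stabilizers $H_x\cap P$. It defines an admissible triple, with the same groups $H_\alpha$ for the simple roots of $M$. Write $\Theta_M\subset\Theta$ and $m_M$ for its weights and multiplicities.

\subsection{Vogan \texorpdfstring{$L$}{L}-packets}\label{subsec:packets}

Let $T\subset G$ be a real maximal torus. Let $\sigma_T$ be the Galois involution of its lattices, extended linearly. A root or weight is \textbf{imaginary} if $\sigma_T$ acts on it by $-1$. Let $M$ be the centralizer of the split part of $T$.

Let $\Lambda$ be a genuine character of the $\rho$-cover of $T(\BR)$, with differential $\lambda$. Let $\Psi$ be a positive system of imaginary roots for which $\lambda$ is weakly dominant. These data define a relative limit of discrete series $\tau(\Lambda,\Psi)$ of $M(\BR)$, possibly zero. For any real parabolic subgroup $P$ with Levi factor $M$, put
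\[
I(\Lambda,\Psi)=\Ind_{P(\BR)}^{G(\BR)}\tau(\Lambda,\Psi)\qquad\text{(normalized induction)}.
\]
We call $\Lambda$ non-resonant if \eqref{eq:NR} holds with $\lambda'=\sigma_T\lambda$.

Now let $G$ be quasi-split, and let $\vphi$ be a parameter on $W_\BR=\BC^\times\sqcup j\BC^\times$. A maximal torus $\wh T\subset\wh G$ is \textbf{adapted} if it is centralized by $\vphi(\BC^\times)$ and normalized by $\vphi(j)$. It is then dual to a real maximal torus $T$, with $\sigma_T=\Ad\,\vphi(j)$, and $\vphi$ determines a character $\Lambda$. We call $\wh T$ \textbf{final} if there is no root space on which $\vphi(\BC^\times)$ acts trivially and $\vphi(j)$ acts by $-1$. Final tori exist.

We use the following form of the local Langlands correspondence \cite[Ch.~11--14]{ABV}, \cite{Sh}. Take $\wh T$ final, and choose $\Psi$ and $P$ so that $I(\Lambda,\Psi)$ is in Langlands position. Twisting by $\beta\in H^1(\BR,T)$ gives a representation $I_\beta$ of a pure inner form. The nonzero $I_\beta$ are the standard modules of $\Pi^\Vg(\vphi)$, and they are irreducible if $\vphi$ is generic. The map $\wh T^{\sigma_T}\to\CS_\vphi$ is onto. If $I_{\beta_\Fw}$ has a Whittaker functional for the datum $\Fw$, then
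\begin{equation}\label{eq:LLC}
\chi_{I_\beta}(s)=\pr{\beta-\beta_\Fw}s,\qquad s\in\wh T^{\sigma_T}.
\end{equation}
The pairing is that of Tate--Nakayama. Recall that $H^1(\BR,T)$ is killed by $2$.

\subsection{The distinguished character}\label{subsec:conj}

Let the triple be strongly tempered, with $G$ quasi-split. Put $\Theta^+=\{v\in\Theta\mid\pr\rho v>0\}$.

\begin{defin}\label{def:dual}
We say that $X$ has \textbf{dual representation} $V_X$ if the following hold.
\begin{enumerate}
\item $V_X$ is a symplectic representation of $\wh G\rtimes\mathrm{Gal}(\BC/\BR)$ whose weights are the elements of $\Theta$, each occurring once.
\item The set $\Theta^+\smallsetminus s_\alpha\Theta^+$ is empty for $\alpha$ of type U. For $\alpha$ of type T, it consists of the two elements $v_\alpha\neq v'_\alpha$.
\end{enumerate}
\end{defin}

For a parameter $\vphi$ and a semisimple $s\in S_\vphi$, put $\CH=Z_{\wh G}(s)^\circ\cdot\vphi(W_\BR)$. Let $\CT$ be the normalizer in $\CH$ of a Borel pair of $Z_{\wh G}(s)^\circ$. Following \cite[\S2.3]{WZ3}, we call $V_X$ \textbf{anomaly free under endoscopy} if for all such $(\vphi,s)$ one can write
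\begin{equation}\label{eq:anomaly}
V_X^{s=-1}|_\CT=\Sigma\oplus\Sigma^\vee,\qquad\det\Sigma=\chi^2\cdot\eta_s|_\CT,
\end{equation}
where $\chi$ is a character of $\CT$ and $\eta_s$ is a character of $\CH$. This is the $\eta_s$ of \eqref{eq:omega}, where $\eta_s\circ\vphi$ is viewed as a character of $\BR^\times$.

\begin{rmk}
For a Gross-Prasad triple, $\Theta=\{\pm e_i\pm f_j\}$ and $V_X$ is the tensor product of the standard representations. The set $\Theta^+$ is given by the interlacing order of the coordinates. For the ten models, the colors and $V_X$ are computed in \cite{WZ1}. In \cite[\S3]{WZ3}, formula \eqref{eq:omega} is worked out in both cases and matched with the characters of \cite{GP1} and \cite{WZ2}.

The condition $v_\alpha\ne v'_\alpha$ excludes $(\SO_{2n+1},\SO_2\ltimes N)$. That model is the Gross-Prasad triple for $\SO_{2n+1}\times\SO_2$ with the trivial character on $\SO_2$, so it is covered as well.
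\end{rmk}

\begin{rmk}
Condition \eqref{eq:anomaly} is not automatic. Take $G=\SL_2^3/\mu_2$ and $H=\PGL_2$, with $\mu_2$ and $H$ diagonal. Let $s=(\diag(i,-i),\diag(i,-i),1)$, and let $\vphi(j)$ act by $s_{\alpha_1}s_{\alpha_2}$. On $\wh T$ one has $\det\Sigma=\pm\alpha_3^\vee$, while $\chi\in\BZ\alpha_3^\vee$ and $\eta_s=0$. Part (1) of Conjecture \ref{conj} and formula \eqref{eq:chi} still hold for this triple.
\end{rmk}

\section{Some regular coadjoint orbits}\label{sec:orbits}

\subsection{The torsors \texorpdfstring{$X_y$}{Xy}}

Let the triple be admissible. Call $y\in\bt^*$ \textbf{stable} if $\pr vy\neq0$ for all $v\in\Theta$. Call it \textbf{good} if it is stable and regular.

\begin{lem}\label{lem:nonopen}
Let $B'$ be a Borel subgroup outside the open $H$-orbit. View $y\in\bt^*$ as a character of $\Fb'$. If $y=\zeta$ on $\Fh\cap\Fb'$, then $y$ is not stable.
\end{lem}

\begin{proof}
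The spherical subgroup $H$ has finitely many orbits on the flag variety, and we induct on the codimension. There is a simple root $\alpha$ such that a general point $B''$ of the line $P'/B'$ of type $\alpha$ lies in a larger orbit. The orbit of $B'$ meets this line in a finite set, so $\Fh\cap\Fp'\subset\Fb'$. The character $y$ of $\Fb'$ and the character $s_\alpha y$ of $\Fb''$ agree on $\Fb'\cap\Fb''$. Hence $s_\alpha y=\zeta$ on $\Fh\cap\Fb''$.

If $B''$ is not in the open orbit, induction applies. Otherwise $H\cap P'$ is conjugate to $H_\alpha$ and lies in $B'$. In type U, $y$ vanishes on its Lie algebra and $\zeta$ does not, which is impossible. In type T, $\zeta$ vanishes on it, so $y$ vanishes on a color.
\end{proof}

Let $\mathbf M=\{(x,p)\in X\times\Fg^*\mid p=\zeta_x\text{ on }\Fh_x\}$. This is a twisted cotangent bundle, with moment map $(x,p)\mapsto p$.

\begin{lem}\label{lem:torsor}
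\begin{enumerate}
\item Let $y$ be stable. Then $G$ acts simply transitively on the fibre of $\mathbf M\to\bt^*/W$ over $y$. The moment map is smooth along this fibre and takes regular values on it, that is, values in $\Fg^*_{\mathrm{reg}}$.
\item Let $T$ be a maximal torus and let $y\in\Ft^*\subset\Fg^*$ be good. Then $X_y$ is a $T$-torsor, contained in the open orbit of each Borel subgroup containing $T$. If $T\subset M$, then $X_y\simeq(X_M)_y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p$ lie over $y$, with $p|_\Fh=\zeta$. The Borel subgroups whose nilradical is killed by $p$ form a projective variety. By Lemma \ref{lem:nonopen}, this variety lies in the open $H$-orbit, which is affine. So it is finite and $p$ is regular. Hence $p$ restricts to $y$ on exactly one of these Borel subalgebras $\Fb'$.

Conversely, $\Fb'$ determines $p$, since $\Fg=\Fh\oplus\Fb'$. Thus $H$ acts simply transitively on the set of such $p$. A moment map is smooth wherever the action is free. This proves (1), and the first assertion of (2) follows. Finally, $X_y\to(X_M)_y$ is a map of $T$-torsors.
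\end{proof}

In particular, fix $B=TU$ and a point $x_0$ of its open orbit. Then $X_y$ meets $x_0U$ in a single point $x(y)$, which depends algebraically on $y$.

\subsection{Variation of the torsors}

Let the triple be strongly tempered, with $G$ quasi-split. Fix a real Borel pair $(B,T_0)$ and write $\sigma=\sigma_{T_0}$. A Whittaker datum $\Fw$ is itself a strongly tempered triple, with empty set of weights. Call its variety $X^\Fw$. For a real maximal torus $T$ and a good $y\in\Ft^*(\BR)$, put
\[
c(y)=[X_y]-[X^\Fw_y]\in H^1(\BR,T).
\]
This depends only on the stable class of $(T,y)$. So we may identify $T$ with $T_0$, equipped with a Galois action $\sigma_T=w\sigma$. Every involution of this form occurs, because $G$ is quasi-split.

\begin{lem}\label{lem:jump}
Assume Definition \ref{def:dual}(2). If $T=T_0$, then $c(y)=0$. In general, for good $y,y'\in\Ft^*(\BR)$ and $s\in\wh T^{\sigma_T}$,
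\[
\pr{c(y')}s=\pr{c(y)}s\prod v(s).
\]
The product runs over the pairs $\pm v$ of imaginary weights for which $\pr v{iy}$ and $\pr v{iy'}$ have opposite signs.
\end{lem}

\begin{proof}
Real points are Zariski dense, so we can choose real base points in the open $B$-orbits of $X$ and $X^\Fw$. For good $y\in\Ft_0^*$, let $e_y:X^\Fw_y\to X_y$ be the isomorphism of torsors sending $x^\Fw(y)$ to $x(y)$. These isomorphisms are compatible with complex conjugation.

The group $W$ acts on the family of such isomorphisms, through any representatives in $G$. Define a cocycle by $w(e_{w^{-1}y})=e_y\,a_w(y)$. If $\sigma_T=w\sigma$, then $c(y)$ is the class of $a_w(y)$. This proves the first assertion.

Put $A_v(y)=v(\pr vy)\in T_0(\BC)$. We claim that
\begin{equation}\label{eq:aw}
a_w(y)=\mathrm{const}\cdot\prod_{v\in\Theta^+\smallsetminus w\Theta^+}A_v(y).
\end{equation}
This has the shape of the splitting invariant of \cite{LS}. Modulo constants, $A_{-v}=A_v^{-1}$, so both sides are cocycles. We may therefore take $w=s_\alpha$. By Lemma \ref{lem:torsor}(2), we may work in the Levi factor $L$ of $P_\alpha$. Changing the base points only changes the constant.

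In type T, there is a homomorphism $\GL_2\to L$ with $\diag(t_1,t_2)\mapsto v_\alpha(t_1)v'_\alpha(t_2)^{-1}$, and we compute in $\GL_2$. Take $H_\alpha=\diag(*,1)$, $y=\diag(y_1,y_2)$ and $n=\sm0110$. Then
\begin{align*}
x(y)&=\sm1z1{1+z},& z&=\tfrac{y_1}{y_2-y_1},& x(y)n&=x(s_\alpha y)\,\diag\big(\tfrac{y_2}{y_2-y_1},\tfrac{y_1-y_2}{y_1}\big),\\
x^\Fw(y)&=\sm1{z'}01,& z'&=\tfrac{k}{y_2-y_1},& x^\Fw(y)n&=x^\Fw(s_\alpha y)\,\diag(z',-1/z'),
\end{align*}
where $k\ne0$ describes the Whittaker character. The quotient of the two diagonal matrices is $\diag(y_2/k,k/y_1)$. This is \eqref{eq:aw} at $s_\alpha y$. In type U, both torsors are computed as in the second line, and the quotient is constant. This proves the claim.

The involution $v\mapsto-\sigma_Tv$ preserves $\Theta^+\smallsetminus w\Theta^+$. An orbit with two elements contributes a constant times the coboundary of $A_v(y)$. The fixed points are the positive imaginary weights. For these, $A_v(y')/A_v(y)=v(r)$ with $r$ real. This cocycle is trivial if $r>0$, and it pairs with $s$ to give $v(s)$ if $r<0$.
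\end{proof}

\begin{lem}\label{lem:cayley}
Let $y_0\in\Ft^*(\BR)$ be stable, with stabilizer $W_0\subset W$. Let $s\in\wh T^{\sigma_T}$ be trivial on the coroots orthogonal to $y_0$. Then $\pr{c(y)}s$ takes a single value on all good $y$ near $y_0$ that are real for some Galois action in $W_0\sigma_T$.
\end{lem}

\begin{proof}
The Kostant section gives a real regular $p_0\in\Fg^*$ over $y_0$. Let $L$ be the centralizer of its semisimple part. It is quasi-split with Weyl group $W_0$. The points $y$ of the statement are real points of $\Fl^*/\!/L$ near $y_0$.

By Lemma \ref{lem:torsor}(1), the preimage of $\Fl^*_{\mathrm{reg}}$ in $\mathbf M$ is, near $y_0$, a smooth family of $L$-torsors over $\Fl^*/\!/L$. So its class in $H^1(\BR,L)$ is locally constant. At a good $y$, realized in $\Fl^*(\BR)$, this class is the image of $[X_y]$. The same holds for $X^\Fw$. Since $s$ is central in $\wh L$, the pairing with $s$ factors through $H^1(\BR,L)$ by \cite[Thm.~1.2]{Kot}.
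\end{proof}

\section{Translation of functionals}\label{sec:translation}

In this section the triple is strongly tempered. For $\mu\in X^*$, a \textbf{$\mu$-wall} is a hyperplane $\pr v\lambda=k$ in $\bt^*$ with
\[
v\in\Theta,\qquad k\in\tfrac12+\BZ,\qquad k\,(k+\pr v\mu)<0.
\]

\subsection{Shift operators}

Let $\DD=\bigoplus_\mu\DD_\mu$ be the ring of differential operators on the complex variety $G/U$, graded by the right action of $\bT$. It contains $R=\BC[\bt^*]$. We write elements of $R$ as $\phi(\blam)$, acting by $\phi(\lambda)$ on functions of weight $\lambda-\rho$.

For each simple root $\alpha$, let $L$ be the Levi factor of $P_\alpha$. The fibre $P_\alpha/U$ of $G/U\to G/P_\alpha$ is a finite quotient of $(\BC^2\smallsetminus0)\times Z_L^\circ$. Consider the Fourier transform
\[
x_1\mapsto\partial_2,\quad x_2\mapsto-\partial_1,\quad\partial_1\mapsto-x_2,\quad\partial_2\mapsto x_1
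\]
along these fibres. It defines the Gelfand--Graev automorphism $s_\alpha$ of $\DD$ \cite{BBP,GR}. This automorphism commutes with $G$, fixes the image of $U(\Fg)$, maps $\DD_\mu$ to $\DD_{s_\alpha\mu}$, and acts on $R$ by the reflection.

Let $\mathcal J$ be the left ideal generated by the elements $Y+i\zeta(Y)$, $Y\in\Fh$. Put
\[
N=\DD/\mathcal J,\qquad\CA=N^H.
\]
Since $H$ is connected, $\CA$ is the subspace of $N$ killed by $\mathcal J$. It is a graded algebra, and it acts on the vectors killed by $\mathcal J$ in any $\DD$-module. Restriction to $HB/U\simeq H\times\bT$ gives a homomorphism
\[
\res:\CA\to\DD(\bT)=\bigoplus_\mu f_\mu R.
\]

\begin{lem}\label{lem:free}
Each $N_\mu$ is a free $R$-module, and $\CA_0=R$.
\end{lem}

\begin{proof}
Using the $s_\alpha$, we may assume that $\mu$ is dominant. The space $\DD_\mu$ consists of the sections of a filtered sheaf on $G/B$. Its associated graded is the line bundle $\mathcal O(\mu)$ on $\tilde\Fg=G\times^B\Fu^\perp$, which has no higher cohomology \cite[Thm.~2.4]{Br}.

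The symbols of $\Fh\oplus\bt$ cut out in $\tilde\Fg$ the union of the conormal bundles of the $H$-orbits. This has codimension $\dim\Fh+\dim\bt$, so the symbols form a regular sequence. Their Koszul complex is a resolution by acyclic sheaves. Hence it has no higher homology on global sections. So $\mathrm{gr}\,\DD_\mu$ is free over $S(\Fh\oplus\bt)$, and $\DD_\mu$ is free over $U(\Fh)\otimes R$. This proves the first assertion. The same resolution gives
\[
N_0\otimes_R\BC_\lambda=\Gamma(Q_\lambda),\qquad Q_\lambda=D_\lambda\otimes_{U(\Fh)}\BC_{-i\zeta},
\]
where $D_\lambda$ is the sheaf of twisted differential operators on $G/B$.

Suppose that the $H$-equivariant submodule of $Q_\lambda$ supported off the open orbit is nonzero. Let $B'$ lie in an orbit which is open in its support. By Kashiwara's equivalence, the submodule gives a twisted equivariant connection on that orbit. Consider the action of $H\cap B'$ on its fibre. It shows that $\zeta$ is trivial on $H\cap B'$, and that $\lambda-\rho$ is integral on the image of $(H\cap B')^\circ$ in $\bT$. By Lemma \ref{lem:nonopen}, this image has positive dimension. So $\lambda$ lies in a countable union of hyperplanes.

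Now let $a\in\CA_0$. Subtracting an element of $R$, we may assume $\res(a)=0$. Then $a$ vanishes in $N_0\otimes_R\BC_\lambda$ for all $\lambda$ off these hyperplanes. By freeness, $a=0$.
\end{proof}

\begin{lem}\label{lem:rankone}
Let $\chi$ be a $W$-conjugate of a weight $\chi_0$ with $f_{\chi_0}$ regular. There is $a\in\CA_\chi$ with $\res(a)=f_\chi\phi(\blam)$, where $\phi$ vanishes only on $\chi$-walls.
\end{lem}

\begin{proof}
For $\chi=\chi_0$, take $a=f_\chi$. It remains to show that the property passes from $a$ to $s_\alpha(a)$. We have $HP_\alpha/U=H\times^{H_\alpha}(P_\alpha/U)$. So $\res$ factors, compatibly with $s_\alpha$, through the analogue of $\CA$ for the action of $H_\alpha$ on $P_\alpha/U$. We compute on the cover $(\BC^2\smallsetminus0)\times Z_L^\circ$, with coordinates $(x_1,x_2,z)$.

Suppose that $\alpha$ has type T. Choose $x_1,x_2$ to be eigenvectors for $\Fh_\alpha$. Then $f_\chi=x_1^{m_1}x_2^{m_2}\chi(z)$, with $m_1=\pr{v_\alpha}\chi$ and $m_2=\pr{v'_\alpha}\chi$. By Lemma \ref{lem:rho}, modulo $\Fh_\alpha$ we have
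\[
x_1\partial_1=\pr{v_\alpha}\blam-\tfrac12,\qquad x_2\partial_2=\pr{v'_\alpha}\blam-\tfrac12 .
\]
Write $x^{[m]}=x^m$ for $m\geq0$ and $x^{[m]}=\partial^{-m}$ for $m<0$. An invariant of weight $\chi$ and its transform have the form
\[
a=x_1^{[m_1]}x_2^{[m_2]}\chi(z)\phi_0(\blam),\qquad
s_\alpha(a)=\pm x_1^{[-m_2]}x_2^{[-m_1]}\chi(z)\phi_0(s_\alpha\blam).
\]
For $m<0$ we have $x^{[m]}=x^m\prod_{0\le l<-m}(x\partial-l)$. For $m=m_1$ or $m_2$, these factors define $\chi$-walls. So the property holds for $a$ exactly when $\phi_0$ vanishes only on $\chi$-walls. The same criterion then gives it for $s_\alpha(a)$.

Suppose that $\alpha$ has type U. The relation imposed by $\Fh_\alpha$ is $x_1\partial_2=k$ with $k\ne0$. The algebra of invariants is $\DD(\bT)$, with $x_1^{-1}=\partial_2/k$. The Fourier transform sends $x_1$ to $kx_1^{-1}$. So it sends $f_\chi\phi(\blam)$ to a nonzero multiple of $f_{s_\alpha\chi}\phi(s_\alpha\blam)$.
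\end{proof}

\begin{lem}\label{lem:shift}
For each $\mu\in X^*$, there are $r_{\pm\mu}\in\CA_{\pm\mu}$ with
\[
r_{-\mu}r_\mu=b(\blam),\qquad r_\mu r_{-\mu}=b(\blam-\mu),
\]
where the polynomial $b$ vanishes only on $\mu$-walls.
\end{lem}

\begin{proof}
Write $\mu=\chi_1+\chi_2$, with $\chi_1=\mu+2l\rho$ and $\chi_2=-2l\rho$. For large $l$, Lemma \ref{lem:rankone} applies to both. Let $\Pi$ be an irreducible hypersurface which is not a $\mu$-wall. We claim that, in one of the two orders, the product $a$ of the two resulting operators has $\res(a)=f_\mu\phi$ with $\phi|_\Pi\ne0$.

This is clear unless $\Pi$ is a hyperplane $\pr v\lambda=k$ with $v\in\Theta$ and $k\in\frac12+\BZ$. In that case $k$ and $k+\pr v\mu$ have the same sign. Their sum is also the sum of $k+\pr v{\chi_1}$ and $k+\pr v{\chi_2}$. So one of the latter two numbers has that sign, and we apply the corresponding operator first. This proves the claim.

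Apply the claim also to $-\mu$ and $\Pi+\mu$. We obtain $a'\in\CA_{-\mu}$ such that $a'a\in\CA_0=R$ does not vanish identically on $\Pi$.

For any $a_1\in\CA_\mu$, we have $(aa')a_1=a(a'a_1)$ with $aa'\ne0$. So $\CA_\mu$ has rank one over $R$. It is also the kernel of a map $N_\mu\to N_\mu\otimes\Fh^*$ of free modules. Since $R$ is factorial, $\CA_\mu=r_\mu R$ for some $r_\mu$. Thus $b=r_{-\mu}r_\mu$ divides every $a'a$, and no $\Pi$ as above lies in its zero set. The second identity follows by applying $\res$.
\end{proof}

\subsection{The translation principle}

\begin{pro}\label{pro:translation}
Let $\mu\in X^*(T)$, and suppose that $\lambda$ and $\lambda+\mu$ are weakly $\Psi$-dominant. If $\lambda$ lies on no $\mu$-wall, then
\[
m(I(\Lambda,\Psi))=m(I(\Lambda\mu,\Psi)).
\]
\end{pro}

\begin{proof}
Let $K$ be a maximal compact subgroup. The Harish-Chandra module of $I(\Lambda,\Psi)$ is the space of sections of a standard Harish-Chandra sheaf \cite{HMSW}, \cite[Ch.~XI]{KV}. The $K_\BC$-orbit of this sheaf lies over the open orbit in the variety of parabolic subgroups of the type of $P$. Its fibre is the closed orbit which defines $\tau(\Lambda,\Psi)$. This description requires dominance only for the imaginary roots. Twisting the sheaf by a line bundle gives $I(\Lambda\mu,\Psi)$.

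So $\DD_{\pm\mu}$ act between the two Harish-Chandra modules. Each operator lies in a finite-dimensional $G$-submodule $E\subset\DD$. By the Casselman--Wallach theorem \cite{BK}, the resulting map on the tensor product with $E$ extends to a continuous $G(\BR)$-map of globalizations.

Transposition with respect to the invariant volume form on $G/U$ makes $\DD$ act on the left on the dual spaces. It replaces the parameters $\lambda,\lambda+\mu$ by their negatives, which does not affect the hypothesis. By Lemma \ref{lem:shift}, $r_\mu$ and $r_{-\mu}$ are then isomorphisms between the two spaces of continuous $(\Fh,i\zeta)$-eigenfunctionals. They commute with $H(\BR)$, since they are $H$-invariant modulo $\mathcal J$. Apply this to each stabilizer $H_x$ in \eqref{eq:mult}.
\end{proof}

\section{Geometric multiplicity formula}\label{sec:formula}

\subsection{The formula}

\begin{thm}\label{thm:orbit}
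Let the triple be strongly tempered and let $\Lambda$ be non-resonant. Choose a good $y\in\Ft^*(\BR)$ such that $iy$ is $\Psi$-dominant and $\pr v{iy}\pr v\lambda\ge0$ for all imaginary $v\in\Theta$. Then
\[
m(I(\Lambda,\Psi))=\begin{cases}1,&X_y(\BR)\neq\emptyset,\\0,&X_y(\BR)=\emptyset.\end{cases}
\]
\end{thm}

Here $G$ need not be quasi-split. Put $\lambda_c=\frac12(\lambda-\sigma_T\lambda)$. A suitable $y$ is obtained by perturbing $\lambda_c/i$. The proof occupies the rest of this section.

\subsection{A growth estimate}

Let $P_0=M_0U_0\supset B$ be a minimal real parabolic subgroup. Let $A_0$ be the identity component of the real split center of $M_0$. Let $K$ be a maximal compact subgroup adapted to $M_0$. Recall that the $K$-orbit of $B$ is Zariski dense in the flag variety.

For $\chi\in\CC$, fix an expression $\chi=\sum t_i\chi_i$ with $t_i>0$ and $f_{\chi_i}$ regular. Put
\[
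\|x\|_\chi=\prod_i\max_{k\in K}|f_{\chi_i}(xk)|^{t_i},\qquad x\in X(\BR).
\]
Each maximum is a norm of evaluation at $x$, viewed as a linear form on the irreducible module generated by $f_{\chi_i}$. So $\|x\|_\chi>0$, and it changes by a bounded factor under bounded translations. Moreover,
\begin{equation}\label{eq:norm}
\|xa\|_\chi\le C\chi(a)\|x\|_\chi\quad\text{for dominant }a\in A_0.
\end{equation}

\begin{lem}\label{lem:growth}
Let the triple be admissible and let $\chi\in\CC$. Suppose that $\pi$ has a $G(\BR)$-continuous norm with $\|\pi(a)\|\le C\chi(a)$ for dominant $a\in A_0$. Let $e\mapsto F_e$ be a continuous equivariant map $\pi\to C^\infty(X(\BR),\CL)$. Then
\[
|F_e(x)|\le q(e)\|x\|_\chi
\]
for some continuous seminorm $q$.
\end{lem}

\begin{proof}
We first find a polar decomposition. Every limit of conjugates of $\Fh$ in the Grassmannian is complementary to some Borel subalgebra. This follows from the polar decomposition of \cite[\S5]{KKSS}, applied to $X(\BC)$. So, after moving $x$ by $K$, we may assume that $\Fh_x$ lies in a fixed compact set of complements of $\Fb$. Then $x\in x_0P_0(\BR)$, where $x_0$ is one of finitely many real points of the open $B$-orbit.

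Fix a regular $\chi_0\in\Fa_0^*(\BR)$. The group $H_x\cap P_0$ meets the radical of $P_0$ trivially, so it is anisotropic. Hence there is a unique $p_x\in\Fh_x^\perp$ which restricts to $\chi_0$ on $\Fp_0$, and $p_x$ is bounded. Conjugating $M_0$, we may assume that it is the centralizer of $p_{x_0}$. It then contains $H_{x_0}\cap P_0$.

Write $x=x_0amu$, with $a\in A_0$, $m$ in the compact factor of $M_0(\BR)$, and $u\in U_0(\BR)$. Since $p_x=u^{-1}p_{x_0}$, the element $u$ is bounded. So $\Fh_{x_0a}$ is uniformly transversal to $\Fp_0$. It also contains $\Fh_{x_0}\cap\Fp_0$, which is a complement of $\Fb$ in $\Fp_0$. Hence $\Fh_{x_0a}$ stays in a compact set of complements of $\Fb$. Since $\|x_0a\|_\chi\ge c\chi(a)$, it suffices to prove $|F_e(x_0a)|\le q(e)\chi(a)$ for such $a$.

Put $\ell(e)=F_e(x_0)$. By \cite{BK}, $\ell$ is bounded by a Sobolev norm of the given norm. We may first smooth $e$ by a test function on $H_{x_0}(\BR)$, without changing $\ell(e)$. Using $\Fg=\Fh_{x_0}+\Fp_0$ and integrating by parts, we get $|\ell(e)|\le\sum_i\|\pi(D_i)e\|$ with $D_i\in U(\Fp_0)$. Let $\vartheta(a)$ be the largest of $1$ and the numbers $\alpha(a)^{-1}$, for $\alpha$ simple. Then, for some fixed $k$,
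\begin{equation}\label{eq:crude}
|F_e(x_0a)|\le\sum_i\|\pi(a)\pi(\Ad(a^{-1})D_i)e\|\le q_1(e)\,\vartheta(a)^k\chi(a).
\end{equation}

Let $Y_\alpha$ span $\Fh_{x_0}\cap\Fp_\alpha$. The element $Y=\alpha(a)^{-1}\Ad(a^{-1})Y_\alpha$ lies in $\Fh_{x_0a}$ and has the same image as $Y_\alpha$ in $\Fg/\Fb$. So $Y$ is bounded. In type T, the eigenvalues of its image in the semisimple quotient of $\Fp_\alpha$ are fixed nonzero multiples of $\alpha(a)^{-1}$. Thus $\alpha(a)^{-1}$ is bounded. In type U,
\[
F_{\pi(Y)e}(x_0a)=i\alpha(a)^{-1}\zeta_{x_0}(Y_\alpha)F_e(x_0a),\qquad\zeta_{x_0}(Y_\alpha)\ne0 .
\]
If $\vartheta(a)$ is large, it is attained at a root of type U. Applying this identity $k$ times removes the factor $\vartheta(a)^k$ from \eqref{eq:crude}.
\end{proof}

\subsection{Parabolic induction}

Let $P=MU_P\supset P_0$ be real. Let $A_M$ be the identity component of the real split center of $M$, and put $\rho_P=\rho|_{\Fa_M}$.

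\begin{pro}\label{pro:induction}
Let $\tau$ be an irreducible unitarizable representation of $M(\BR)$, and let $\nu\in\Fa_M^*(\BR)$. Suppose that $\nu-\rho_P=\chi|_{\Fa_M}$ for some $\chi\in\CC$. Then
\[
m\big(\Ind_{P(\BR)}^{G(\BR)}(\tau\otimes e^\nu)\big)=m_M(\tau\otimes e^{\nu-\rho_P}).
\]
\end{pro}

\begin{proof}
Call the induced representation $\pi$, and put $\tau'=\tau\otimes e^{\nu-\rho_P}$. For $e\in\tau$, let $\delta_e$ be the distribution vector of $\pi$ supported at the identity coset, with mass $e$. By Frobenius reciprocity, equivariant maps $u\mapsto F_u$ from $\pi$ to $C^\infty(X(\BR),\CL)$ correspond to $P(\BR)$-maps $\Phi$ from $\tau'$ to generalized sections of $\CL$. The correspondence is $\Phi(e)=F_{\delta_e}$.

On $X_P(\BR)$, the orbits of $P(\BR)$ are open. So $\Phi(e)$ is smooth there, and it descends to $X_M(\BR)$. This gives a restriction map to $\Hom_{M(\BR)}(\tau',C^\infty(X_M(\BR),\CL))$. We show that it is bijective.

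On $\Fa_0$, the form $\nu-\rho_P$ is the average of the conjugates of $\chi$ under the Weyl group of $M$. So it is dominant, and it is at most $\chi$ on the $M$-dominant cone.

For surjectivity, apply Lemma \ref{lem:growth} to $X_M$ and $\tau'$. Given a map on $X_M(\BR)$, it shows that the corresponding sections over $X_P(\BR)$ are bounded by $q(e)\|x\|_\chi$. Their extensions by zero are locally bounded on $X(\BR)$, and they define $\Phi$.

For injectivity, give $\pi$ the norm $\int_K\|u(k)\|\,dk$. A change of variables on $K$ gives $\|\pi(a)\|\le e^{\nu-\rho_P}(a)\le\chi(a)$ for dominant $a$. So Lemma \ref{lem:growth} applies to $\pi$.

Let $u\in\pi$ have compact support in the big cell, with integral $e$ over the opposite unipotent radical. Let $a_t\in A_M$ go to infinity along a strictly dominant ray, and let $\omega$ be the central character of $\tau'$. Then $u_t=\omega(a_t)^{-1}\pi(a_t)u$ tends to $\delta_e$. So $F_{u_t}$ tends to $\Phi(e)$ as a generalized section. Since $|\omega(a_t)|=\chi(a_t)$, inequality \eqref{eq:norm} gives
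\[
|F_{u_t}(x)|\le\chi(a_t)^{-1}q(u)\|xa_t\|_\chi\le Cq(u)\|x\|_\chi.
\]
Hence $\Phi(e)$ is a locally bounded measurable section. It is determined by its restriction to $X_P(\BR)$, whose complement has measure zero.
\end{proof}

\subsection{Discrete series with large parameter}

In this subsection the triple is admissible and $T$ is elliptic. Put $A=A_G$, and choose $K$ with $T(\BR)\subset KA$.

\begin{pro}\label{pro:ds}
Suppose that $|\Lambda|$ agrees on $A$ with some $\chi\in\CC$. Let $\mu\in X^*(T)$ be $\Psi$-dominant with $\sigma_T\mu=-\mu$, and suppose that $y=\mu/i$ is good. Put $\tau_n=\tau(\Lambda\mu^n,\Psi)$. For large $n$, $m(\tau_n)$ is $1$ if $X_y(\BR)\ne\emptyset$, and $0$ otherwise.
\end{pro}

\subsubsection{Rescaling}
Write $\Psi=\Psi_c\sqcup\Psi_{nc}$ for the compact and noncompact roots, with half sums $\rho_c$ and $\rho_{nc}$. Let $e_n\in\tau_n$ be a unit highest weight vector of the lowest $K^\circ$-type $\lambda+n\mu+\rho_{nc}-\rho_c$. The group $T(\BR)=Z_G(\BR)T(\BR)^\circ$ acts on it by a character $\Lambda_0\mu^n$.

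Choose root vectors with $(E_\gamma,E_{-\gamma})=1$, and with $E_\gamma^*=E_{-\gamma}$ or $-E_{-\gamma}$ according as $\gamma$ is compact or not. Put
\[
\Box=\sum_{\gamma\in\Psi_c\sqcup-\Psi_{nc}}E_\gamma^*E_\gamma.
\]
The compact terms kill $e_n$. The Casimir operator therefore acts on $e_n$ as $(\lambda+n\mu)^2-(\rho_c-\rho_{nc})^2-2\Box$. It also acts by the scalar $(\lambda+n\mu)^2-(\rho_c+\rho_{nc})^2$. So $\Box e_n=\kappa e_n$, where $\kappa=2(\rho_c,\rho_{nc})$ does not depend on $n$. For any functional $\ell$, the function $F(g)=\ell(\tau_n(g)e_n)$ thus satisfies
\begin{equation}\label{eq:system}
F(gt)=(\Lambda_0\mu^n)(t)F(g)\quad(t\in T(\BR)),\qquad\Box F=\kappa F.
\end{equation}

Fix a $K$-invariant Euclidean norm on $\Fg(\BR)$, and let $|g|$ be the associated left-invariant distance from $1$. Let $\Fq$ be the orthogonal complement of $\Ft(\BR)$. It carries the symplectic form $y([Z,Y])$. Put
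\[
F^g(Z)=F(g\exp(n^{-1/2}Z)),\qquad Z\in\Fq.
\]
For $Y\in\Fq$, the right derivative $n^{-1/2}R_Y$ acts on $F^g$ by an operator independent of $g$. By the Campbell--Hausdorff formula, its coefficients converge in $C^\infty_{\mathrm{loc}}$ to those of
\[
\nabla_Y=\partial_Y+\tfrac i2\,y([Z,Y]).
\]
So $n^{-1}(\Box-\kappa)$ converges to the elliptic operator $\Box_\infty=\sum\nabla_{E_\gamma}^*\nabla_{E_\gamma}$, and interior elliptic estimates hold uniformly in $n$ and $g$. In particular, for $Y\in\Fg(\BR)$,
\begin{equation}\label{eq:elliptic}
|R_YF(g)-in\,y(Y)F(g)|\le C\sqrt n\,|Y|\sup_{|Z|\le1}|F^g(Z)|.
\end{equation}

Since $\mu$ is strictly dominant, each commutator $[\nabla_{E_\gamma},\nabla_{E_\gamma}^*]$ is a positive constant. So $\Fq$ has complex coordinates $z_\gamma$, compatible with the symplectic form, in which $\nabla_{E_\gamma}$ is a multiple of $\partial/\partial\bar z_\gamma+z_\gamma$. The common kernel of these operators consists of the functions
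\begin{equation}\label{eq:gauss}
\phi(z)\,e^{-|z|^2},\qquad\phi\text{ entire}.
\end{equation}

\subsubsection{Concentration}
When computing $m(\tau_n)$, we replace $\zeta$ by $n\zeta$ in the definition of $\CL$. For $x\in X(\BR)$, put
\[
D(x)=\big\|(y-\zeta_x)|_{\Fh_x(\BR)}\big\|,\qquad d(x)=\inf\{|g|\mid g\in G(\BR)^\circ,\ D(xg)=0\}\in[0,\infty].
\]

\begin{lem}\label{lem:agmon}
There is $r>0$ with the following property, for all large $n$. Let $F$ be a section of $\CL$ satisfying \eqref{eq:system}, such that $u(x)=|F(x)|/\|x\|_\chi$ is bounded. Then
\[
u(x)\le e^{\,r-\sqrt n\,d(x)}\sup_{\sqrt n\,d\le r}u .
\]
In particular, $u=0$ wherever $d=\infty$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:proper}
D\ge c\min(d,1).
\end{equation}
Suppose that $D(x_k)\to0$. Then $(x_k,p_k)\in\mathbf M(\BR)$ for some $p_k\to y$. So $x_kg_k\in X_{y_k}(\BR)$, with $g_k\to1$ and $y_k\to y$ in $\Ft^*(\BR)$. Write $x_kg_k=x(y_k)t_k$ with $t_k\in T(\BC)$. As this point is real, $t_k\bar t_k^{-1}$ is bounded. So $t_k$ is bounded modulo $T(\BR)$, and hence modulo $A$. Thus, modulo $A$, a subsequence of $x_k$ converges to a point $x_0\in X_y(\BR)$.

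At such a point, $\Fh_{x_0}\cap\Ft=0$ and $y([\Fh_{x_0},\Fh_{x_0}])=0$. So $\Fh_{x_0}(\BR)$ projects isomorphically onto a Lagrangian subspace $\Fq_0\subset\Fq$. For small $Z$ in a complement of $\Fq_0$, both $D(x_0\exp Z)$ and $d(x_0\exp Z)$ are therefore comparable to $|Z|$. This proves \eqref{eq:proper}.

For $Y\in\Fh_x$, we have $R_YF(x)=in\zeta_x(Y)F(x)$. So \eqref{eq:elliptic} gives
\[
\sqrt n\,D(x)u(x)\le C\sup_{|g|\le n^{-1/2}}u(xg).
\]
Take $r$ large and $n\ge r^2$. By \eqref{eq:proper}, whenever $\sqrt n\,d(x)>r$, the value $u(x)$ is at most $e^{-1}$ times this supremum. Iterate this inequality. At least $\sqrt n\,d(x)-r$ steps are needed to reach the set $\sqrt n\,d\le r$. Chains which never reach it contribute nothing, because $u$ is bounded.
\end{proof}

\subsubsection{Proof of Proposition \ref{pro:ds}}
We begin with the upper bound. An equivariant map from $\tau_n$ is determined by the image $F$ of $e_n$. By Lemma \ref{lem:growth}, Lemma \ref{lem:agmon} applies to $F$. If $X_y(\BR)=\emptyset$, then $F=0$.

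Otherwise $X_y(\BR)=x_0T(\BR)$. Suppose that $m(\tau_n)\ge2$ for infinitely many $n$. Then we can choose $F_n$ with $F_n(x_0)=0$ and $\sup_{\sqrt n\,d\le r}u_n=1$. Put $f_n(Z)=F_n(x_0\exp(n^{-1/2}Z))$. These functions are locally uniformly bounded, so a subsequence converges in $C^\infty_{\mathrm{loc}}$ to a solution $f$ of $\Box_\infty f=0$. Since $u_n$ is $T(\BR)$-invariant, the normalization gives $f\neq0$.

Equivariance under $H_{x_0}(\BR)$ becomes, in the limit,
\[
f(Y+Z)\,e^{\frac i2y([Y,Z])}=f(Z),\qquad Y\in\Fq_0.
\]
Since $f(0)=0$, the function $f$ vanishes on $\Fq_0$. By Lemma \ref{lem:agmon} and the elliptic estimates, $|f|$ and $|\nabla f|$ decay exponentially on $\Fq/\Fq_0$. Integration by parts on $\Fq/\Fq_0$ gives $\nabla_{E_\gamma}f=0$ for all $\gamma$. So $f$ has the form \eqref{eq:gauss}. But a Lagrangian subspace is a real form of $\Fq$, so $f=0$. This contradiction shows that $m(\tau_n)\le1$ for large $n$.

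For the lower bound, we estimate matrix coefficients. Write $\tau_n=\tau_n^u\otimes\delta$, with $\tau_n^u$ unitary and $\delta$ a fixed positive character. Put $c_n(g)=\pr{\tau^u_n(g)e_n}{e_n}$. This is a bounded solution of \eqref{eq:system} for $G\times G$ acting on $G$, with parameter $(y,-y)$.

For this action, $D$ vanishes exactly on $T(\BR)$, and to first order, because $y$ is regular. It is also bounded below as $g$ goes to infinity modulo $A$. Indeed, $\Ad(g^{-1})$ then contracts the nilradical of some proper real parabolic subalgebra. The elliptic regular element $y$ is nonzero on every such nilradical, and these form a compact family. So \eqref{eq:proper} holds, and the proof of Lemma \ref{lem:agmon} gives
\begin{equation}\label{eq:coef}
|c_n(g)|\le C\exp\big(-c\sqrt n\,\mathrm{dist}(g,T(\BR))\big).
\end{equation}
As before, any limit $f$ of the functions $c_n(\exp(n^{-1/2}Z))$ has the form \eqref{eq:gauss}. It satisfies $f(-Z)=\overline{f(Z)}$ and $f(0)=1$. So $f=e^{-|z|^2}$.

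Let $x_0\in X_y(\BR)$. Using a right Haar measure, put
\[
\ell(e)=\int_{H_{x_0}(\BR)}\pr{\tau_n(h)e}{e_n}\,e^{-in\zeta_{x_0}(h)}\,dh.
\]
The group $H_{x_0}$ meets $T$ trivially, so it embeds as a closed algebraic subgroup of $G/Z_G$. Hence $\delta$ and the volume on $H_{x_0}(\BR)$ grow at most exponentially in the distance from $T(\BR)$. By \eqref{eq:coef}, the integral converges for $e=e_n$ and large $n$.

By the Casselman--Wallach theorem, $\phi\mapsto\tau_n(\phi)e_n$ maps the rapidly decreasing functions on $G(\BR)$ onto $\tau_n$. So the integral defines a continuous equivariant functional on all of $\tau_n$. Substitute $h=\exp(n^{-1/2}Y)$. Since $y=\zeta_{x_0}$ on $\Fh_{x_0}$, the oscillating factors cancel. Dominated convergence gives
\[
n^{(\dim H)/2}\,\ell(e_n)\longrightarrow\int_{\Fq_0}e^{-|z|^2}\,dz>0.
\]
Hence $m(\tau_n)\ge1$ for large $n$. \qed

\subsection{Proof of Theorem \ref{thm:orbit}}

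Let $\nu$ be the real part of $\lambda|_{\Fa_M}$. By Lemma \ref{lem:rho}, we can fix an integer $l$ with $\chi=\nu+(2l-1)\rho\in\CC$.

Choose $\mu\in X^*(T)$ with $\sigma_T\mu=-\mu$, in a general direction very close to that of $\lambda_c+\epsilon(iy)_c$, where $\epsilon>0$ is small. Then $\mu$ has the same signs as $iy$ on the imaginary roots and weights. It has the same sign as $\lambda_c$ on each $v\in\Theta$ with $\pr v{\lambda_c}\neq0$.

If $\pr v\lambda\in\frac12+\BZ$, then \eqref{eq:NR} gives $\pr v\lambda\pr v{\lambda_c}>0$. So for large $n$, $\lambda$ lies on no $(2l\rho_P+n\mu)$-wall. Apply Proposition \ref{pro:translation} to this shift, then Proposition \ref{pro:induction}, and then Proposition \ref{pro:ds} for $X_M$. The last step requires $\mu/i$ to be good for $X_M$. This holds because each $v\in\Theta_M$ pairs nontrivially with an imaginary root. We find that $m(I(\Lambda,\Psi))$ is $1$ or $0$, according as $(X_M)_{\mu/i}$ has a real point or not.

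It remains to replace $\mu/i$ by $y$. No element of $\Theta_M$ is fixed by $\sigma_T$. So a non-imaginary element of $\Theta_M$ vanishes in codimension two on $\Ft^*(\BR)$. Hence $\mu/i$ and $y$ are joined by a path of real points which are good for $X_M$. The class of the torsor is constant along this path. Finally, $(X_M)_y\simeq X_y$ by Lemma \ref{lem:torsor}. \qed

\section{The reduction and the basic cases}\label{sec:reduction}

We now prove Theorem \ref{thm:main}. The triple is strongly tempered and $G$ is quasi-split.

\subsection{Multiplicity one in the packet}

Let $\vphi$ be generic and non-resonant, and let $\wh T$ be final. Choose $y$ as in Theorem \ref{thm:orbit}. Twisting by $\beta\in H^1(\BR,T)$ replaces $X_y$ by its twist. So $m(I_\beta)=1$ if $\beta=[X_y]$, and $m(I_\beta)=0$ otherwise. This proves Part (1).

The same argument for the Whittaker triple gives $\beta_\Fw=[X_y^\Fw]$. By \eqref{eq:LLC},
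\begin{equation}\label{eq:chi}
\chi_{\pi_\vphi}(s)=\pr{c(y)}s,\qquad s\in\wh T^{\sigma_T}.
\end{equation}
From now on we assume the hypothesis of Part (2). Write $\Theta(s)=\{v\in\Theta\mid v(s)=-1\}$.

\subsection{The basic cases}

Let $\CI$ be the collection of sets $I$ of $\sigma$-fixed simple roots such that
\[
\sum_{\alpha\in I}\alpha=\mu_I+\sigma\mu_I\quad\text{for some }\mu_I\in X^*.
\]
It is a group under the symmetric difference $\triangle$. Whittaker data form a torsor under the cokernel of $T_0(\BR)\to\pi_0(T_{0,\mathrm{ad}}(\BR))$. The group $\CI$ is dual to this cokernel, through $t\mapsto\prod_{\alpha\in I}\mathrm{sgn}\,\alpha(t)$.

For $\beta\in I\in\CI$, the sum $\sum_{\alpha\in I}\pr\alpha{\beta^\vee}$ is even. A connected Dynkin diagram with at least two vertices has an end vertex for which this sum is odd. So the roots in $I$ are pairwise orthogonal. If $I,I'\in\CI$, any two roots of $I\cup I'$ lie together in $I$, $I'$ or $I\triangle I'$. So they too are orthogonal.

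For a set $J$ of orthogonal $\sigma$-fixed simple roots, put $w_J=\prod_{\alpha\in J}s_\alpha$. Let $T_J$ be the torus with Galois action $\sigma_J=w_J\sigma$. Its imaginary roots are $\pm J$. Call $s\in\wh T^{\sigma_J}$ \textbf{basic} if $\alpha^\vee(s)=-1$ for all $\alpha\in J$.

For $I\in\CI$, the element $\mu_I(-1)$ is basic. Conversely, the component of a basic $s$ contains $\mu(-1)$ for some $\mu\in X^*$ with $\sigma_J\mu=-\mu$. Then $\mu+\sigma\mu=\sum_{\alpha\in J}\pr\mu{\alpha^\vee}\alpha$, with odd coefficients. So $J\in\CI$.

If $s$ is basic, then $Z_{\wh G}(s)^\circ$ has no imaginary roots. So $\sigma_J$ preserves a positive system for it. Hence \eqref{eq:anomaly} applies to $\CT=\wh T\cdot\vphi(W_\BR)$, for any $\vphi$ with adapted torus $\wh T_J$. In particular, $\Theta(s)$ contains no imaginary weight. Since $\veps(\frac12,\Sigma\oplus\Sigma^\vee)=\det\Sigma(-1)$, we also get
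\begin{equation}\label{eq:basic}
\omega_\vphi(s)=1\quad\text{for basic }s.
\end{equation}

\begin{lem}\label{lem:imag}
Let $I,I'\in\CI$ and $J\subset I\cup I'$. Every imaginary weight of $T_J$ lies in the span of the coroots of $J$. If $J\subset I$, there are none.
\end{lem}

\begin{proof}
Let $\alpha\in I$ have type T, and suppose that $\sigma$ exchanges its colors. Then both are orthogonal to the other roots of $I$, so both are imaginary for $T_I$. As their sum is $\alpha^\vee$, one of them lies in $\Theta(\mu_I(-1))$. This is impossible. So $\sigma$ fixes the colors of all roots in $I\cup I'$.

Let $v\in\Theta^+$ be imaginary for $T_J$. Then $w_Jv\notin\Theta^+$. Apply the reflections in $J$ one at a time. By Definition \ref{def:dual}(2), some product of them takes $v$ to a color of a root in $J$. Hence $\sigma v=v$ and $w_Jv=-v$, which is the first assertion. If $J\subset I$, then $\pr{2\rho}v=\sum_{\alpha\in I}\pr\alpha v=2\pr{\mu_I}v$. This contradicts Lemma \ref{lem:rho}.
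\end{proof}

For $I\in\CI$, put $d(I)=\pr{c(y)}s$, where $y\in\Ft_I^*(\BR)$ is good and $s$ is basic. By Lemmas \ref{lem:jump} and \ref{lem:imag}, this does not depend on $y$. It does not depend on $s$ either. Indeed, the quotient of two basic elements is trivial on the coroots of $I$. So Lemma \ref{lem:cayley} moves its pairing with $c$ to $T_0$, where $c=0$.

\begin{pro}\label{pro:whittaker}
There is a unique Whittaker datum for which $d(I)=1$ for all $I\in\CI$.
\end{pro}

\begin{proof}
Changing $\Fw$ by $t\in T_{0,\mathrm{ad}}(\BR)$ changes $c(y)$ by the image of the boundary of $t$ in $H^1(\BR,Z_G)$. In $H^1(\BR,T_I)$, this is the class of $\prod_{\alpha\in I}\alpha^\vee(\alpha(t))$. So $d(I)$ is multiplied by $\prod_{\alpha\in I}\mathrm{sgn}\,\alpha(t)$. It therefore suffices to show that $d$ is a character of $\CI$.

Let $I,I'\in\CI$, and put
\[
J=I\cup I',\qquad J_1=I\cap I',\qquad J_2=I\smallsetminus I',\qquad J_3=I'\smallsetminus I.
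\]
The elements $s=\mu_I(-1)$ and $s'=\mu_{I'}(-1)$ are fixed by $\sigma_J$. Let $E_k\subset\Ft_J^*(\BR)$ be the subspace orthogonal to the coroots of $J_k$. Its general point is stable, by Lemma \ref{lem:imag}. By Lemma \ref{lem:cayley}, near general points of $E_3$, $E_2$ and $E_1$ respectively, we have
\[
\pr{c(y)}s=d(I),\qquad\pr{c(y)}{s'}=d(I'),\qquad\pr{c(y)}{ss'}=d(I\triangle I').
\]

Let $y_3$ be a general point of $i\BR J_3\subset E_1\cap E_2$. No imaginary weight of $T_J$ vanishes at $y_3$, since it would then be imaginary for $T_I$. By Lemma \ref{lem:jump}, near $y_3$ we have $\pr{c(y)}s=d(I')\,d(I\triangle I')$.

The imaginary weights of $T_J$ in $\Theta(s)$ fall into quadruples $\{\pm v,\pm w_{J_3}v\}$. Let $k$ be the number of these. The weights $v$ and $w_{J_3}v$ agree on $E_3$ and are opposite at $y_3$. So Lemma \ref{lem:jump} gives
\[
d(I)\,d(I')\,d(I\triangle I')=(-1)^k.
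\]

We show that $k$ is even, using \eqref{eq:anomaly} for $T_I$ and $s$. We write characters of $\wh T$ additively. Put $\xi=\sum_{\gamma\in J_3}\gamma$. A $\sigma_I$-invariant cocharacter is orthogonal to $I$ and fixed by $\sigma$. So its pairing with $\xi$ equals its pairing with $2\mu_{I'}$, which is even. Also $\pr\xi{\eta_s}=0$, because $\gamma^\vee(s)=1$ for $\gamma\in J_3$. Hence
\[
\pr\xi{\det\Sigma}\equiv0\pmod4 .
\]
This holds for every $\sigma_I$-stable half $\Sigma$ of $\Theta(s)$, since changing $\Sigma$ changes $\det\Sigma$ by twice an invariant cocharacter.

Outside the quadruples, $-v$ is not in the orbit of $v$ under $\sigma_I$ and $w_{J_3}$. There we can choose $\Sigma$ to be stable under $w_{J_3}$ as well, and this part contributes zero. From each quadruple we take $\{v,\sigma_Iv\}$, which contributes $2\pr\xi v$. By Lemmas \ref{lem:imag} and \ref{lem:rho}, the integer $\pr\xi v=\pr{2\rho}v-2\pr{\mu_I}v$ is odd. So $2k\equiv0\pmod 4$.
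\end{proof}

We fix this Whittaker datum.

\subsection{Reduction to the basic cases}

Let $\vphi$ be any parameter, $\wh T$ any adapted torus, and $s\in\wh T^{\sigma_T}$. For an imaginary weight $v$, the weight spaces of $\pm v$ form a two-dimensional symplectic representation of $W_\BR$. So $\pr v\lambda\in\frac12+\BZ$. Choose a good $y\in\Ft^*(\BR)$ with $\pr v{iy}\pr v\lambda>0$ for all imaginary $v$.

\begin{pro}\label{pro:root}
With this notation, $\pr{c(y)}s=\omega_\vphi(s)$.
\end{pro}

\begin{proof}
Put $\Delta(\vphi,T)=\pr{c(y)}s\,\omega_\vphi(s)$. By Lemma \ref{lem:jump}, it does not depend on $y$. We show that it is invariant under two operations, both of which keep $\CH$ fixed.

\emph{Twisting.} Multiply $\vphi$ by the parameter of a character $\theta$ of $T(\BR)$. Decompose $\Theta(s)$ into orbits under $-1$ and $\sigma_T$. A non-imaginary orbit gives a summand $E\oplus E^\vee$, whose root number is $\det E(-1)$. The twist multiplies this by $\prod\theta(v(-1))$, taken over the weights of $E$; for a pair $v\ne\sigma_Tv$ this means $\theta\big(v(-1)\cdot(\sigma_Tv)(-1)\big)$.

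An imaginary pair $\pm v$, with $k=\pr v\lambda$, has root number
\[
i^{2|k|+1}=\mathrm{sgn}(k)\,(-1)^{k+1/2}.
\]
The twist multiplies $(-1)^{k+1/2}$ by $\theta(v(-1))$. Altogether, the root number is multiplied by the changes in the signs $\mathrm{sgn}(k)$, and by $\theta(z)$, where
\[
z=\prod_{v\in\Theta(s)/\pm}v(-1).
\]
By \eqref{eq:anomaly}, $z=\eta_s(-1)$, where $\eta_s$ is viewed as a cocharacter of $T$. So $(\eta_s\circ\vphi)(-1)$ is also multiplied by $\theta(z)$. By Lemma \ref{lem:jump}, $\pr{c(y)}s$ undergoes the same changes of sign. Hence $\Delta$ is unchanged.

\emph{Cayley transform.} Suppose that $T$ has an imaginary root $\alpha$ with $\alpha^\vee(s)=1$. By Definition \ref{def:dual}(2), no weight is proportional to a coroot. Indeed, such a weight would force $v_\beta=v'_\beta$ for some simple root $\beta$.

First twist $\vphi$ so that $\pr v\lambda\notin\BR$ for every non-imaginary $v$. Then twist it by a large multiple of a general $\mu\in X^*(T)$ with $\sigma_T\mu=-\mu$ and $\pr\mu{\alpha^\vee}=0$. Now $\lambda$ and $s_\alpha\lambda$ have the same signs as $\mu$ on the imaginary weights.

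A parameter is determined by $\lambda$ and the element $\mathsf u=e^{\pi i\lambda}\vphi(j)$ of the Galois form of ${}^LG$. The only conditions are $\mathsf u^2=e^{2\pi i\lambda}$ and $[\lambda,\Ad(\mathsf u)\lambda]=0$ \cite[Ch.~5]{ABV}. The element $\mathsf u$ acts on the subalgebra $\mathfrak{sl}_2$ attached to $\alpha^\vee$, by $-1$ on its Cartan subalgebra. This action is an involution, so $\mathsf u^2$ centralizes that subalgebra. Hence there is $g$ in the corresponding subgroup such that $\mathsf u_1=g\mathsf ug^{-1}$ acts on $\wh T$ by $s_\alpha\sigma_T$.

The pair $(\lambda,\mathsf u_1)$ defines a parameter $\vphi_1$ into $\CH$, with $\eta_s\circ\vphi_1=\eta_s\circ\vphi$. Let $T_1$ be its torus. By our choice of $\lambda$, both $\vphi$ and $\vphi_1$ are non-resonant. So for both of them, the root number of $V_X^{s=-1}$ equals its $\gamma$-factor at $\frac12$.

For any semisimple representation $E$ of $W_\BR$ with data $(\lambda,\mathsf u)$, one has
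\[
\gamma(t,E)=\det(1-e^{\pi it}\mathsf u)\prod_a(2\pi)^{t+a-1}\,\Gamma(1-t-a)\,e^{\pi i(1-t-a)/2}.
\]
Here $a$ runs over the eigenvalues of $\lambda$, and the additive character is normalized by $\veps(\mathrm{sgn})=i$. In dimensions one and two this follows from the duplication and reflection formulas, and both sides are multiplicative. The right side is the same for $(\lambda,\mathsf u)$ and $(\lambda,\mathsf u_1)$. So $\omega_\vphi(s)=\omega_{\vphi_1}(s)$. Now apply Lemma \ref{lem:cayley} at a general point of the $\alpha$-wall near $\mu/i$. It gives $\Delta(\vphi,T)=\Delta(\vphi_1,T_1)$.

\emph{Conclusion.} Each Cayley transform raises the split rank of $T$. So after finitely many steps, $\alpha^\vee(s)=-1$ for every imaginary root $\alpha$. Then no sum of two imaginary coroots is a coroot, so the imaginary roots form a system of type $A_1^k$. Thus $T=T_I$ and $s$ is basic. By \eqref{eq:basic} and Proposition \ref{pro:whittaker}, $\Delta=d(I)=1$.
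\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

It remains to prove Part (2). Let $\vphi$ be generic and non-resonant, and let $s\in S_\vphi$ be semisimple. The element $\vphi(j)$ acts as an involution on the connected centralizer of $s$ and $\vphi(\BC^\times)$. It preserves a maximal torus $\wh T$ of that group. This torus is adapted and contains $s$. If $\wh T$ is final, then \eqref{eq:chi} and Proposition \ref{pro:root} give $\chi_{\pi_\vphi}(s)=\omega_\vphi(s)$.

Otherwise, let $\alpha^\vee$ be a root of $\wh G$ which violates finality. Then $\alpha:\BC^\times\to\wh T$ is $\sigma_T$-invariant. Choose $s'=s\,\alpha(t)$ with $\alpha^\vee(s')=1$. It lies in the same component of $\wh T^{\sigma_T}$ as $s$. So it has the same image in $\CS_\vphi$, and $\omega_\vphi(s')=\omega_\vphi(s)$ by Proposition \ref{pro:root}.

The element $s'$ centralizes the rank one subgroup attached to $\alpha^\vee$. So it lies in the Cayley transform of $\wh T$ through that subgroup. This is an adapted torus whose fixed subgroup has smaller dimension. Repeating the step, we reach a final torus.

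Hence $\omega_\vphi(s)=\chi_{\pi_\vphi}(s)$ for all semisimple $s\in S_\vphi$. In particular, $\omega_\vphi$ is a character of $\CS_\vphi$.

Finally, suppose that a Whittaker datum gives $\chi_{\pi_\vphi}=\omega_\vphi$ for all tempered $\vphi$. For $I\in\CI$, take a tempered $\vphi$ with regular $\lambda$ and adapted torus $\wh T_I$. Then \eqref{eq:chi} and \eqref{eq:basic} give $d(I)=1$. So the datum is the one of Proposition \ref{pro:whittaker}. \qed

\end{document}
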